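\documentclass{amsart}
\usepackage{amssymb}

\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\R{{\mathbf R}}
\def\C{{\mathbf C}}
\def\A{{\mathbf A}}
\def\Qb{\overline{\mathbf Q}}
\def\Cl{{\mathbf C}_\ell}
\def\Gal{\mathrm{Gal}}
\def\End{\mathrm{End}}
\def\GL{\mathrm{GL}}
\def\GSp{\mathrm{GSp}}
\def\Sym{\mathrm{Sym}}
\def\wt{\mathrm{wt}}
\DeclareMathOperator{\ord}{ord}
\def\X{{\mathcal X}}
\def\T{{\mathcal T}}
\def\Oh{\widehat{\mathcal O}}
\def\Zt{\widetilde Z}
\def\fa{{\mathfrak a}}
\def\fg{{\mathfrak g}}
\def\fh{{\mathfrak h}}
\def\fri{{\mathfrak i}}
\def\fm{{\mathfrak m}}
\def\fr{{\mathfrak r}}
\def\fs{{\mathfrak s}}
\def\ft{{\mathfrak t}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\title{An open image theorem for points of bounded height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

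\maketitle

\section{Introduction and notation}

This paper concerns the size of the $\ell$-adic Galois representations
attached to the fibres of a family of abelian varieties, or of any smooth
projective varieties, over a number field. The inertia groups at places not
dividing $\ell$ give rise to the finite symplectic groups studied by
Silverberg and Zarhin \cite{SZ}. We use the inertia groups above $\ell$ to
show that the Galois image is large at almost all algebraic points of bounded
height. The base may have any dimension, and the degrees of the points are
{\em not} assumed to be bounded.

Call a point of the base exceptional if its Galois image is not open in the
monodromy group of the family. Serre showed that the exceptional rational
points form a thin set (\S 10.6 of \cite{Serre}). Cadoret and Tamagawa
\cite{CT} showed that a curve has only finitely many exceptional points of
bounded degree. Algebraic points with generic Picard number were found in
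\cite{Andre} and \cite{MP}, and Hodge generic ones in \cite{BBU}. Masser
\cite{Masser} counted the points of bounded height and degree at which an
abelian scheme acquires endomorphisms. The closest results known to us in
which only the height is bounded concern complex multiplication and
isogenies. See \cite{Colmez}, \cite{SU} and \cite{Habegger}, and also
\cite{KM}, which treats isogeny classes of abelian varieties under the
Mumford--Tate conjecture.

We fix a prime $\ell$, a number field $F\subset\Qb\subset\C$, a smooth
geometrically connected quasi-projective $F$-variety $Z$ of dimension
$d\ge1$, a smooth projective morphism $f:\X\to Z$, and an integer $w\ge0$.
Let $h$ be the absolute logarithmic Weil height, both on affine space and on
$Z$ (for some projective embedding). Let $\Zt$ be the universal pro-finite
\'etale cover of $Z$, let $V$ be the space of sections of $R^wf_*\Q_\ell$ on
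$\Zt$, and let $\Pi\subset\GL(V)$ be the image of $\pi_1(Z)$. Write $\fg$
for the Lie algebra of $\Pi$, and $\fh$ for that of the image of
$\pi_1(Z_{\Qb})$. Then $\fh=\fh_B\otimes\Q_\ell$, where $\fh_B$ is the Lie
algebra of the Zariski closure of the topological monodromy group. It is
semisimple, by 4.2.9 of \cite{HodgeII}.

A point $x\in\Zt(\Qb)$, whose image in $Z$ we also denote by $x$, identifies
$V$ with $H^w(\X_x,\Q_\ell)$. Let $\Pi_x\subseteq\Pi$ be the image of
$\Gal(\Qb/F(x))$ and let $\fg_x$ be its Lie algebra. Let $\fri_x$ be the sum
of the Lie algebras of the images of the inertia groups at all places of $\Qb$
above $\ell$. It is an ideal of $\fg_x$. We say that a simple ideal of $\fh$
is {\em ramified} if it fails to commute with $\fri_x$ for at least one $x$,
and we write $\fr$ for the sum of the ramified ideals.

Our main theorem is as follows.

\begin{thm}[Open Image Theorem]
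For every real number $c$ there is a closed subset $Z'\subsetneq Z$ such that
$$\fr\subseteq\fri_x\subseteq\fg_x\quad
\text{for all } x\in Z(\Qb)\smallsetminus Z'(\Qb)\text{ with } h(x)\le c.$$
Moreover $\fr=\fh$, and $\Pi_x$ is open in $\Pi$ for all these $x$, in each of
the following cases:
\begin{enumerate}
\item[(a)] $\X$ is an abelian scheme over $Z$;
\item[(b)] $\fh_B\otimes\R$ has no compact simple factor;
\item[(c)] $\fh$ is simple.
\end{enumerate}
\end{thm}

The height bound is needed, as the CM points of a modular curve show. The
unramified Fontaine--Mazur conjecture predicts that $\fr=\fh$ for every
family. We do not prove this, but the next corollary holds without it.

\begin{cor}
\label{picard}
For every smooth projective family $f:\X\to Z$ and every $c$, the following
hold for all $x\in Z(\Qb)$ with $h(x)\le c$ outside a proper closed subset of
$Z$. The cohomology class of every algebraic cycle on $\X_x$ has a finite
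orbit under the geometric monodromy group, and $\X_x$ has the same Picard
number as the geometric generic fibre.
\end{cor}

Thus the Noether--Lefschetz locus of a one-parameter family contains only
finitely many points of bounded height.

\begin{cor}
\label{MT}
Fix $g$ and $c$, and consider the isomorphism classes of $g$-dimensional
abelian varieties over $\Qb$ of stable Faltings height at most $c$.
\begin{enumerate}
\item[(i)] For those that are principally polarized, the Lie algebras of the
$\ell$-adic Galois images form finitely many conjugacy classes under
$\GSp_{2g}(\Z_\ell)$.
\item[(ii)] Among those whose adjoint Mumford--Tate group is $\Q$-simple (for
example, those with endomorphism ring $\Z$), all but finitely many satisfy the
Mumford--Tate conjecture for every prime.
\end{enumerate}
\end{cor}

We do not exclude the finitely many exceptions in (ii), and the proof does not
make them explicit.

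Let $\Cl$ be the completion of $\Qb_\ell$, with $\ord\ell=1$ and
$|\ell|=1/\ell$. On vectors we use the maximum norm. The embeddings
$\sigma:\Qb\to\Qb_\ell$ carry a Galois-invariant probability measure $\mu$.
Those that extend a given $\tau:F\to\Qb_\ell$ carry a probability measure
$\mu_\tau$, and $\mu$ is the average of the $\mu_\tau$.

The Diophantine input is the next theorem, proved in \S\ref{concproof}. Its
essential feature is that $\varepsilon$ does not depend on $Y$. The proof uses
interpolation determinants as in \cite{BP}, and was suggested by Josefson's
theorem \cite{Josefson} on pluripolar sets.

\begin{thm}[Concentration Theorem]
Fix $\tau:F\to\Qb_\ell$, real numbers $c,\theta>0$, and a power $r\ge1$ of
$\ell$. There is an $\varepsilon>0$, depending only on $[F:\Q]$, $d$, $\ell$,
$c$, $\theta$ and $r$, with the following property.

Let $Y$ be an integral $F$-scheme, $\varphi:Y\to\A^d_F$ a finite surjective
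morphism of degree $n$, and $M$ a positive integer. Let $s$ be an analytic
function with $|s|\le1$ on the affinoid $\{|\varphi|\le\ell^2r\}$ of
$Y\otimes_\tau\Cl$. Assume that $\varphi$ is \'etale over a point
$a\in\Cl^d$ with $|a|\le r$, and that
$$\sum_{\varphi(y)=a}\min(\ord s(y),M)\le\varepsilon nM.$$
Then the points $y\in Y(\Qb)$ that satisfy $h(\varphi(y))\le c$ and
$$\mu_\tau\{\sigma : |\varphi(\sigma y)|\le r,\
\ord s(\sigma y)\ge 2M\}\ge\theta$$
are not Zariski dense in $Y$.
\end{thm}

We will apply this to finite \'etale covers $Y$ of $Z$. If $\fg_x$ is too
small, then the Hodge--Tate filtrations of a positive proportion of the
conjugates of $x$ lie on one hypersurface, and $s$ will approximate its
equation. Approximating Hodge--Tate periods at finite level is an idea of
Scholze \cite{Torsion}. The determinant argument in Lemma \ref{proportion} is
that of Faltings \cite{Faltings}; see also \cite{LV}.

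\section{Proof of the Concentration Theorem}
\label{concproof}

Let $\kappa=[F:\Q]$. Choose $\lambda\ge1$ so that
\begin{equation}
\label{lambda}
\tfrac12\theta\lambda\log\ell>\kappa c+\log(\ell^2r),
\end{equation}
and let
$$\varepsilon=\frac{\theta}{2\,d!\,(2\lambda)^d}.$$
Given $Y$, $\varphi$, $M$, $s$ and $a$, let
$$\T=\{y\in Y(\Cl) : |\varphi(y)|\le r,\ \ord s(y)\ge 2M\}.$$
Let $R$ be the coordinate ring of $Y$. It is a finite torsion-free module of
rank $n$ over $F[T]=F[T_1,\dots,T_d]$. Fix an embedding of $\Qb$ in $\Cl$
that extends $\tau$. Then $R\otimes_F\Qb$ is dense in the algebra of the
affinoid $\{|\varphi|\le\ell^2r\}$. Changing $s$ by a function of supremum
norm at most $\ell^{-2M}$ affects neither $\T$ nor the hypotheses. We may
therefore assume that $s\in R\otimes_F\Qb$.

Let $\chi(T,S)$ be the characteristic polynomial of multiplication by $s$ on
the $\Qb(T)$-vector space $R\otimes_{F[T]}\Qb(T)$. Write this space as a
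direct sum of cyclic subspaces for $s$, with generators $e_i\in R\otimes_F\Qb$
and monic annihilators $\chi_i(T,S)$. Then
\begin{equation}
\label{cyclic}
\chi=\prod_i\chi_i,\qquad \chi_i(T,s)e_i=0.
\end{equation}
The roots of $\chi$ are integral over $\Qb[T]$, so $\chi_i\in\Qb[T,S]$.

Let $U_k=\ell^2rT_k$, and give the monomial $U^\alpha S^j$ the weight
$\wt(U^\alpha S^j)=|\alpha|+jM$, where $|\alpha|=\sum\alpha_k$. For
$\nu=0,1,2$, let $\|\cdot\|_\nu$ be the Gauss norm of the polydisc
$$|U_k|\le\ell^{-\nu}\quad(1\le k\le d),\qquad |S|\le\ell^{-\nu M}.$$
A monomial $m$ has norm $\|m\|_\nu=\ell^{-\nu\,\wt(m)}$, and $(\varphi,s)$
maps $\T$ into the polydisc with $\nu=2$.

If $\varphi$ is \'etale over $a'$, then
$\chi(a',S)=\prod_{\varphi(y)=a'}(S-s(y))$. Such points $a'$ are dense in
$\{|T|\le\ell^2r\}$, and $|s|\le1$. Thus $\|\chi_i\|_0\le1$ for all $i$.
Taking $a'=a$ gives
$$\prod_i\|\chi_i\|_1=\|\chi\|_1\ge
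\prod_{\varphi(y)=a}\max(\ell^{-M},|s(y)|)\ge\ell^{-\varepsilon nM}.$$
Let $\chi_i^*$ be the sum of those terms of $\chi_i$ whose norm
$\|\cdot\|_1$ is maximal, and let $m_i$ be the leading monomial of $\chi_i^*$
for the lexicographic order. The coefficient of $m_i$ has absolute value at
most $1$, so $\|\chi_i\|_1\le\ell^{-\wt(m_i)}$. Therefore
\begin{equation}
\label{weights}
\sum_i\wt(m_i)\le\varepsilon nM.
\end{equation}

Let $t\ge M$ be an integer, which will tend to infinity with everything else
fixed, and let $\Lambda=\lambda t$. Let $E$ be the space of functions on $\T$
spanned over $\Cl$ by the $m(U,s)e_i$, where $m$ is a monomial of weight at
most $\Lambda$ that is not divisible by $m_i$. If $m_i=U^\alpha S^j$, the
number of such $m$ is at most
$$j(\Lambda+1)^d+|\alpha|(\Lambda+1)^{d-1}(\Lambda/M+1)\le
(2\Lambda)^d\,\wt(m_i)/M.$$
Let $N=n\binom{t+d}{d}\ge nt^d/d!$. By (\ref{weights}),
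\begin{equation}
\label{dimE}
\dim E\le\varepsilon n(2\Lambda)^d\le\theta N/2.
\end{equation}

We claim that every $g\in\Cl[U,S]$ can be written as
\begin{equation}
\label{division}
g=q\chi_i+g'+g'',\qquad \|g'\|_2\le\|g\|_0,\qquad
\|g''\|_2\le\ell^{-\Lambda}\|g\|_0,
\end{equation}
where the monomials of $g'$ have weight at most $\Lambda$ and are not
divisible by $m_i$. Indeed, the division algorithm gives
$g=q_1\chi_i^*+g_1$, where no monomial of $g_1$ is divisible by $m_i$. Since
all terms of $\chi_i^*$ have the same norm, both $\|q_1\chi_i^*\|_1$ and
$\|g_1\|_1$ are at most $\|g\|_1$. Hence
$$\|g-q_1\chi_i-g_1\|_1\le\eta\|g\|_1,\qquad
\eta=\|\chi_i-\chi_i^*\|_1/\|\chi_i\|_1<1.$$
Divide the error in the same way, and continue until its norm $\|\cdot\|_1$
is at most $\ell^{-\Lambda}\|g\|_1$. Then move the terms of weight greater
than $\Lambda$ from the accumulated remainder to the error. These terms have
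norm $\|\cdot\|_2$ at most $\ell^{-\Lambda}\|g\|_1$. Since
$\|\cdot\|_2\le\|\cdot\|_1\le\|\cdot\|_0$, the claim follows.

Choose $b_1,\dots,b_n\in R$ linearly independent over $F(T)$. Some non-zero
polynomial in $\Qb[T]$ multiplies them into $\sum_i\Qb[T,s]e_i$. After
multiplying them by the norm of that polynomial to $F[T]$, we may assume that
they lie in this sum. Let $f_1,\dots,f_N\in R$ be the functions $T^\alpha b_j$
with $|\alpha|\le t$. Each has the form $\sum_i g_i(U,s)e_i$ with
$\|g_i\|_0=O((\ell^2r)^t)$, and the $e_i$ are bounded on $\T$. By
(\ref{cyclic}) and (\ref{division}), on $\T$ we have
\begin{equation}
\label{approx}
f_i=f_i'+f_i'',\qquad f_i'\in E,\qquad |f_i'|\le B,\qquad
|f_i''|\le\ell^{-\Lambda}B,
\end{equation}
where $B=B_0(\ell^2r)^t$ and $B_0\ge1$ does not depend on $t$.

Now suppose that the set $\Sigma$ of points in the theorem is Zariski dense in
$Y$. It is stable under $\Gal(\Qb/F)$, so it is dense in the reduced scheme
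$Y_{\Qb}$. The $f_i$ are linearly independent over $\Qb$. Hence there are
$y_1,\dots,y_N\in\Sigma$ with
$$\Delta=\det(f_i(y_j))\ne0.$$
The $b_j$ are integral over $F[T]$. Thus there are constants $t_0\ge0$ and
$c_p\ge0$ (for $p\le\infty$), independent of $t$ and with almost all $c_p$
zero, such that for every embedding $\sigma:\Qb\to\Qb_p$,
$$\log|\sigma(f_i(y_j))|\le(t+t_0)\log^+|\sigma\varphi(y_j)|+c_p.$$
Let $H(\sigma)$ be the sum over $j$ of the right-hand sides, increased by
$\log N!$ when $p=\infty$. Then $\log|\sigma\Delta|\le H(\sigma)$. The sum over
$p$ of the averages of $H(\sigma)$ is at most $Ntc+O(N\log N)$.

Suppose that $p=\ell$ and $\sigma$ extends $\tau$. Let $k=k(\sigma)$ be the
number of $j$ with $\sigma y_j\in\T$, and consider a $k\times k$ minor taken
from the corresponding columns. Expand it by multilinearity in the rows, using
(\ref{approx}). The terms with more than $\dim E$ rows from $E$ vanish. So the
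minor has absolute value at most $B^k\ell^{-\Lambda(k-\dim E)}$, and Laplace
expansion gives
$$\log|\sigma\Delta|\le H(\sigma)+N\log B-\Lambda(k(\sigma)-\dim E)\log\ell.$$
The $\mu_\tau$-average of $k(\sigma)$ is at least $\theta N$, and the $\sigma$
that extend $\tau$ have $\mu$-measure $1/\kappa$. The product formula and
(\ref{dimE}) now give
$$0\le Ntc+\frac{Nt}{\kappa}
\Bigl(\log(\ell^2r)-\tfrac12\theta\lambda\log\ell\Bigr)+O(N\log N).$$
Since $\log N=O(\log t)$, this contradicts (\ref{lambda}) for large $t$.

\section{Lemmas for the Open Image Theorem}
\label{lemmas}

Replacing $Z$ by a connected finite \'etale cover, and $F$ by the field of
constants of that cover, changes none of the Lie algebras defined above. Sets
of bounded height have images and finite preimages of bounded height. So from
now on we assume that $\Pi$ acts trivially modulo $\ell^2$ on a lattice in
$V$. Then every subgroup of $\Pi$ has connected Zariski closure. In particular
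$\Pi$ preserves each simple ideal of $\fh$.

By a {\em local point} we mean a point $z\in\Zt(\Qb_\ell)$. It lies over some
embedding $\tau:F\to\Qb_\ell$. For example, $\sigma x$ is a local point for
every $x\in\Zt(\Qb)$ and $\sigma:\Qb\to\Qb_\ell$. A local point makes $V$ into
a de Rham representation of the Galois group of a finite extension of
$\Q_\ell$. Write its Hodge--Tate decomposition as
$$V\otimes\Cl=\bigoplus_{j=0}^wV_j(z),$$
where $V_j(z)$ is a sum of copies of $\Cl(-j)$. Let $\Theta(z)$ be the
endomorphism that is multiplication by $j$ on $V_j(z)$. Translating $z$ by an
element of $\pi_1(Z)$ conjugates $\Theta(z)$ by its image in $\Pi$. We use two
known facts.

\begin{enumerate}
\item[(S)] The Lie algebra of the image of inertia at $z$ is the smallest
$\Q_\ell$-subspace of $\End(V)$ whose $\Cl$-span contains $\Theta(z)$
(Theorem 1 of \cite{Sen}). Thus $\Theta(z)\in\fg\otimes\Cl$, and $\fri_x$ is
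the smallest subspace whose $\Cl$-span contains all the $\Theta(\sigma x)$.
\item[(LZ)] If a $\Q_\ell$-local system on a geometrically connected rigid
variety over a finite extension of $\Q_\ell$ is de Rham at one classical point,
then it is de Rham with the same Hodge--Tate weights at all classical points
(Theorem 1.3 of \cite{LZ}). Thus if $J$ is a $\Pi$-stable subspace of a tensor
construction on $V$, the eigenvalues of $\Theta(z)$ on $J\otimes\Cl$, with
their multiplicities, depend only on $\tau$.
\end{enumerate}

We call the eigenvalues of $\Theta(z)$ the {\em weights} at $z$. By (S) and
(LZ), a simple ideal of $\fh$ is ramified if and only if, for some $\tau$, it
has a non-zero weight at every local point over $\tau$. In particular, $\fr$
does not change when $Z$ is replaced by a dense open subset. Neither does
$\Pi$.

We say that $\sigma$ is {\em positive for} $x$ if $\fg/\fg_x$ has a positive
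weight at $\sigma x$.

\begin{lem}
\label{proportion}
If $x\in\Zt(\Qb)$ and $\fr\not\subseteq\fg_x$, then
$$\mu\{\sigma:\sigma\text{ is positive for }x\}\ge
\frac1{[F:\Q](1+w\dim\fg)}.$$
\end{lem}

\begin{proof}
Let $\delta(\sigma)$ be the sum of the weights of $\fg/\fg_x$ at $\sigma x$.
We first show that $\int\delta\,d\mu=0$. Let $\xi$ be the determinant of the
action of $\Gal(\Qb/F(x))$ on $\fg/\fg_x$. This space is a subquotient of
$\End(V)$. So by the Weil conjectures the values of $\xi$ at almost all
Frobenius elements are algebraic numbers whose complex absolute values are all
$1$. On an open subgroup of the inertia group at $\sigma$, the character $\xi$
is the $(-\delta(\sigma))$-th power of the cyclotomic character. View $\xi$ as
an id\`ele class character and restrict it to the id\`eles of $\Q$. Up to a
character of finite order, the result is the $(-k)$-th power of the cyclotomic
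character, where $k=[F(x):\Q]\int\delta\,d\mu$. Its Frobenius values have
absolute value $1$, so $k=0$.

Choose a ramified ideal $\fs\not\subseteq\fg_x$, and an embedding $\tau$ over
which $\fs$ has a non-zero weight. Suppose that $\sigma$ extends $\tau$ and
that all the weights of $\fg/\fg_x$ at $\sigma x$ are zero. Then the subalgebra
$(\fs\cap\fg_x)\otimes\Cl$ contains the eigenspaces of $\Theta(\sigma x)$ on
$\fs\otimes\Cl$ with non-zero eigenvalue. These generate a non-zero ideal of
$\fs\otimes\Cl$, since they are normalized by the remaining eigenspace. The
formation of the largest ideal of $\fs$ contained in $\fs\cap\fg_x$ commutes
with extension of scalars. Hence that ideal is non-zero and
$\fs\subseteq\fg_x$, a contradiction.

So the $\sigma$ at which $\fg/\fg_x$ has a non-zero weight have measure at
least $1/[F:\Q]$. Let $p_1$ be the measure of those that are positive for $x$,
and $p_2$ the measure of the others. We have $\delta\le w\dim\fg$ on the first
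set, $\delta\le-1$ on the second, and $\delta=0$ elsewhere. Therefore
$p_2\le p_1w\dim\fg$, and the lemma follows.
\end{proof}

Let $n_j=\dim(V_0(z)\oplus\dots\oplus V_j(z))$. This is a sum of Hodge
numbers, so it does not depend on $z$. Let
$$W=\bigotimes_{j=0}^w\wedge^{n_j}V,\qquad
L(z)=\bigotimes_{j=0}^w\wedge^{n_j}\bigl(V_0(z)\oplus\dots\oplus V_j(z)\bigr)
\subseteq W\otimes\Cl.$$
The line $L(z)$ is the full eigenspace for the smallest weight of $W$ at $z$.
We view $\Sym^DW^*$ as the space of forms of degree $D$ on $W$ with
coefficients in $\Q_\ell$.

\begin{lem}
\label{ideal}
Fix $\tau$ and $D\ge1$. The space $J_D\subset\Sym^DW^*$ of forms that vanish
on $\gamma L(z)$ for all $\gamma\in\Pi$ is the same for all local points $z$
over $\tau$.
\end{lem}

\begin{proof}
Let $e$ be the smallest weight of $W$. The eigenspace of $\Theta(z)$ on
$\Sym^DW^*\otimes\Cl$ with eigenvalue $-De$ is a line, whose non-zero elements
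do not vanish on $L(z)$. The other eigenspaces vanish on $L(z)$. So a
$\Pi$-stable subspace $J$ vanishes on $L(z)$ if and only if $-De$ is not a
weight of $J$ at $z$. By (LZ) this condition does not depend on $z$. The space
$J_D$ is the largest $\Pi$-stable subspace that satisfies it.
\end{proof}

\begin{prop}
\label{forms}
Fix $\tau$. There is an integer $D\ge1$ such that, for every $x\in\Zt(\Qb)$,
some form $P_x\in\Sym^DW^*\smallsetminus J_D$ vanishes on $L(\sigma x)$ for
all $\sigma$ that extend $\tau$ and are positive for $x$.
\end{prop}

\begin{proof}
Let $m$ be the number of positive weights of $\fg$ over $\tau$, counted with
multiplicity. Let $O\subset\End(V)\otimes\Cl$ be the conjugacy class that
contains the $\Theta(z)$. It is a variety defined over $\Q_\ell$, and taking
the eigenline with smallest eigenvalue defines a $\Q_\ell$-morphism
$L:O\to{\mathbf P}(W)$. The stabilizer of the line $L(\Theta)$ in the Lie
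algebra $\End(V)\otimes\Cl$ is the sum of the eigenspaces of
$\mathrm{ad}\,\Theta$ with eigenvalue $\le0$. It follows that for a local point
$z$ over $\tau$, the Zariski closure of $\Pi\cdot L(z)$ has dimension at least
$m$.

For a Lie subalgebra $\fa\subseteq\fg$, let $O(\fa)$ be the set of
$\Theta\in O\cap(\fa\otimes\Cl)$ such that $\mathrm{ad}\,\Theta$ has fewer than
$m$ positive eigenvalues on $\fa\otimes\Cl$. It is a union of connected
components of $O\cap(\fa\otimes\Cl)$. Let $Q(\fa)$ be the Zariski closure of
$L(O(\fa))$. Both sets are defined over $\Q_\ell$.

We claim that $\dim Q(\fa)<m$. A tangent vector $v$ to $O(\fa)$ at $\Theta$
lies in $\fa\otimes\Cl$. Write $v=\sum v_j$ with $[\Theta,v_j]=jv_j$. Then
$v_j\in\fa\otimes\Cl$, and $v_0=0$ because $v$ is tangent to $O$. Thus
$v=[u,\Theta]$ with $u=-\sum v_j/j$. The differential of $L$ sends $v$ to the
tangent vector defined by the action of $u$ on $L(\Theta)$, which depends only
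on the $v_j$ with $j>0$. So this differential has rank less than $m$ everywhere
on $O(\fa)$. The claim follows, since the characteristic is zero.

As $\fa$ runs through the projective scheme of subalgebras of $\fg$, the sets
$L(O(\fa))$ form a constructible family. Therefore the sum of the degrees of
the irreducible components of $Q(\fa)$ is bounded by some $D$ independent of
$\fa$. Then $Q(\fa)$ is the zero set of forms of degree $D$, which may be taken
with coefficients in $\Q_\ell$. By the claim, one of them does not vanish on
$\Pi\cdot L(z)$, and so does not lie in $J_D$. Take $\fa=\fg_x$. If $\sigma$
extends $\tau$ and is positive for $x$, then $\Theta(\sigma x)\in O(\fg_x)$ by
(S), so $L(\sigma x)\in Q(\fg_x)$.
\end{proof}

\begin{lem}
\label{periods}
Assume that the Hodge bundles $R^{w-j}f_*\Omega^j_{\X/Z}$ are free, and that
there is a finite \'etale morphism $\psi$ from $Z$ onto an open set
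$\{q\ne0\}\subset\A^d_F$, where the polynomial $q$ is divisible by all the
coordinates. Fix $\tau$, and let $K$ be the closure of $\tau(F)$. Let $S$ be an
affinoid in the analytification of $Z\otimes_\tau K$, and let $\widetilde S$ be
the set of local points over $\tau$ that lie above $S$. Then there is a map
$\omega:\widetilde S\to W\otimes\Cl$ such that
\begin{enumerate}
\item[(i)] $\omega(z)$ spans $L(z)$ for every $z\in\widetilde S$, and
\item[(ii)] each coordinate of $\omega$ is a uniform limit of functions, each
of which comes from an analytic function on the preimage of $S$ in
$Y\otimes_\tau\Cl$ for some finite subcover $Y$ of $\Zt\to Z$.
\end{enumerate}
\end{lem}

\begin{proof}
After enlarging $S$, we may assume that it is defined by $|\psi|\le\rho$ and
$|q(\psi)|\ge\rho^{-1}$, where $\rho$ is a power of $\ell$. Extend scalars to
$\Qb_\ell$ and adjoin all $\ell$-power roots of the coordinates of $\psi$. The
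resulting object of the pro-\'etale site of $S$ is finite \'etale over a
rational subset of a perfectoid polydisc, so it is affinoid perfectoid. The
preimage $S_\infty$ of $S$ in $\Zt\otimes_\tau\Qb_\ell$ is a limit of finite
\'etale objects over it, and so is also affinoid perfectoid (see Lemmas 4.5 and
4.6 of \cite{Scholze}). Let $\Oh$ be the completed structure sheaf. By Lemma
4.10 of \cite{Scholze}, we have $H^1(S_\infty,\Oh)=0$, and $\Oh(S_\infty)$ is
the completion, for the supremum norm, of the union of the algebras of analytic
functions at finite level.

The sheaf $R^wf_*\Q_\ell\otimes\Oh$ has an increasing filtration, the relative
Hodge--Tate filtration, whose $j$-th quotient is
$R^{w-j}f_*\Omega^j_{\X/Z}\otimes\Oh(-j)$ (see \S 2.2 of \cite{CS}, which rests
on \cite{Scholze}). On $S_\infty$ this sheaf is $V\otimes\Oh$ and the quotients
are free. By the vanishing of $H^1$, the module $V\otimes\Oh(S_\infty)$ has a
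basis $u_1,u_2,\dots$ whose first $n_j$ members generate the $j$-th step, for
every $j$. At $z\in\widetilde S$ the filtration specializes to a Galois-stable
filtration of $V\otimes\Cl$ whose $j$-th quotient is a sum of copies of
$\Cl(-j)$. Its $j$-th step must therefore be $V_0(z)\oplus\dots\oplus V_j(z)$.
Let $\omega=\bigotimes_j(u_1\wedge\dots\wedge u_{n_j})$.
\end{proof}

We next compare $\Theta(\sigma x)$ with its complex counterpart. Given
$x\in\Zt(\Qb)$, let $V_B=H^w(\X_x(\C),\Q)$, so that $V=V_B\otimes\Q_\ell$, and
view $\fh_B$ inside $\End(V_B)$. Let $\Theta_\infty$ be multiplication by $j$
on $H^{j,w-j}\subseteq V_B\otimes\C$.

\begin{lem}
\label{compare}
The subspace $\fh_B$ is a Hodge substructure of $\End(V_B)$. If
$\iota:\C\to\Cl$ is an isomorphism of fields and $\sigma$ is its restriction to
$\Qb$, then there is a $\beta\in\GL(V\otimes\Cl)$ such that
\begin{enumerate}
\item[(i)] $\Theta(\sigma x)=\beta\,\iota(\Theta_\infty)\,\beta^{-1}$;
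\item[(ii)] $\beta$ normalizes $\fh\otimes\Cl$, and preserves the line spanned
by each algebraic cycle class;
\item[(iii)] if $\X$ is an abelian scheme, then $\beta$ normalizes each simple
ideal of $\fh\otimes\Cl$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a basis of $\Z_\ell(1)$. For a smooth projective variety $X$ over $\Qb$,
the Hodge decomposition (transported by $\iota$) and the Hodge--Tate
decomposition at $\sigma$ \cite{FaltingsHT} are two isomorphisms
$$H^*(X(\C),\Q)\otimes\Cl\cong\bigoplus_jH^{*-j}(X,\Omega^j)\otimes_\sigma\Cl.$$
Let $\beta$ be the first followed by the inverse of the second. It commutes
with pull-backs and cup products, and multiplies each cycle class by a scalar.
For $X=\X_x$ it satisfies (i).

The Zariski closure $H$ of the topological monodromy group is reductive and
preserves a non-degenerate bilinear form on $V_B$. Hence it is the pointwise
stabilizer of the spaces $(V_B^{\otimes k})^H$, for $k\ge1$. By 4.1.1 of
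\cite{HodgeII}, the space $(V_B^{\otimes k})^H$ is the intersection of the
K\"unneth summand $V_B^{\otimes k}$ of $H^{kw}(\X_x^k(\C),\Q)$ with the image
of the cohomology of a smooth compactification of the $k$-th fibre power of
$\X_{\Qb}$. So this space is stable under $\Theta_\infty$ and under $\beta$,
and both normalize the Lie algebra of $H$. This proves the first assertion and
(ii).

Hodge classes on abelian varieties are absolute Hodge classes \cite{Deligne},
and their \'etale and de Rham components correspond under the $\ell$-adic
comparison isomorphism \cite{Blasius}. Thus in case (iii), $\beta$ fixes all
Hodge classes in the spaces $\End(V_B)^{\otimes k}$. Up to a scalar it is
therefore a point of the Mumford--Tate group of $V_B$. This group is connected
and normalizes the Hodge substructure $\fh_B$, and (iii) follows.
\end{proof}

\begin{lem}
\label{definite}
Let $A$ be an $\fh_B$-stable $\Q$-subspace of $V_B$ or of $\End(V_B)$ that
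consists of Hodge classes. Then $\fh_B$ acts trivially on $A$.
\end{lem}

\begin{proof}
The monodromy group has connected Zariski closure, so it preserves $A$. It also
preserves a lattice in $A$ and a polarization form, which is definite on $A$.
Hence it acts on $A$ through a finite group.
\end{proof}

\begin{prop}
\label{cases}
In cases {\rm(a)}, {\rm(b)} and {\rm(c)} of the Open Image Theorem we have
$\fr=\fh$.
\end{prop}

\begin{proof}
Fix $x$, and let $\fs$ be a simple ideal of $\fh$. We need a $\sigma$ such that
$\Theta(\sigma x)$ does not commute with $\fs$. By Lemma \ref{definite},
$\Theta_\infty$ commutes with no simple ideal of $\fh_B$. Case (c) follows from
this and Lemma \ref{compare}.

In case (a), let $\ft$ be the simple ideal of $\fh_B$ with
$\fs\subseteq\ft\otimes\Q_\ell$. Choose a simple ideal $\ft_1$ of
$\ft\otimes\C$ that does not commute with $\Theta_\infty$. The automorphisms of
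$\C$ permute the simple ideals of $\ft\otimes\C$ transitively, so we can choose
$\iota$ with $\iota(\ft_1)\subseteq\fs\otimes\Cl$. Now apply (i) and (iii) of
Lemma \ref{compare}.

In case (b), suppose that $\Theta_\infty$ commutes with a simple ideal of
$\fh_B\otimes\C$. This ideal and its complex conjugate then have type $(0,0)$.
So a polarization gives a definite invariant form on a simple ideal of
$\fh_B\otimes\R$, which is therefore compact, contrary to the hypothesis. By
Lemma \ref{compare}, it follows that $\Theta(\sigma x)$ commutes with no simple
ideal of $\fh\otimes\Cl$.
\end{proof}

\section{Proof of the Open Image Theorem}

It is enough to show that
$$\Sigma=\{x\in Z(\Qb) : h(x)\le c,\ \fr\not\subseteq\fg_x\}$$
is not Zariski dense. Indeed, suppose that $\fr\subseteq\fg_x$, and let $\fs$
be a ramified ideal. Then $\fri_x\cap\fs$ is an ideal of $\fs$ that contains
$[\fri_x,\fs]$, and $[\fri_x,\fs]\ne0$ by (S) and (LZ). Thus
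$\fr\subseteq\fri_x$. Further, $\fg=\fh+\fg_x$ because $\Gal(\Qb/F(x))$ is open
in $\Gal(\Qb/F)$. So in cases (a), (b) and (c), Proposition \ref{cases} gives
$\fg_x=\fg$.

Suppose that $\Sigma$ is dense. After shrinking $Z$, we may assume that the
hypotheses of Lemma \ref{periods} hold. Then $Z$ is affine, so there is a
finite surjective morphism $\varphi:Z\to\A^d_F$. Choose $c'>0$ with
$h(\varphi(x))\le c'$ for all $x\in\Sigma$. Choose a lift to $\Zt$ of each
$x\in\Sigma$. Let
$$\theta=\frac1{2[F:\Q](1+w\dim\fg)}.$$
By Lemma \ref{proportion}, for each $x\in\Sigma$ there is a $\tau$ such that
the $\sigma$ that are positive for $x$ have $\mu_\tau$-measure at least
$2\theta$. Replacing $\Sigma$ by a dense subset, we may assume that $\tau$ does
not depend on $x$. By the definition of the height, for $r>1$ we have
$$\mu_\tau\{\sigma:|\varphi(\sigma x)|>r\}\le[F:\Q]\,c'/\log r.$$
So there is a power $r$ of $\ell$ such that, for all $x\in\Sigma$,
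\begin{equation}
\label{many}
\mu_\tau\{\sigma:|\varphi(\sigma x)|\le r,\
\sigma\text{ is positive for }x\}\ge\theta.
\end{equation}
Let $\varepsilon$ be given by the Concentration Theorem for $c'$, $\theta$ and
$r$.

Take $D$ and the forms $P_x$ from Proposition \ref{forms}. Fix a basis of $W$,
and let $\|P\|$ be the largest absolute value of a coefficient of a form $P$.
Fix a complement to $J_D$ in $\Sym^DW^*$. By Lemma \ref{ideal}, we may replace
each $P_x$ by its projection to this complement, and then scale it so that
$\|P_x\|=1$. The unit sphere of the complement is compact, and a finite union
of non-dense subsets of $Z$ is not dense. Hence there is a form $P\notin J_D$
with $\|P\|=1$ such that
$$\Sigma_M=\{x\in\Sigma:\|P_x-P\|\le\ell^{-2M}\}$$
is Zariski dense for every $M$.

Apply Lemma \ref{periods} to the affinoid $S=\{|\varphi|\le\ell^2r\}$. The map
$\omega$ is bounded, so after scaling it we have $|\omega|\le1$. Let
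$$\tilde s=P(\omega):\widetilde S\to\Cl.$$
Choose $a\in\Qb_\ell^d$ with $|a|\le r$ over which $\varphi$ is \'etale. The
set $\Phi$ of points of $\widetilde S$ above $a$ is a finite union of
$\pi_1(Z)$-torsors. Give it the invariant probability measure for which these
torsors have equal mass.

We claim that $\tilde s\ne0$ almost everywhere on $\Phi$. Let $z\in\Phi$. If
$\tilde s$ vanishes at the translate of $z$ by an element with image
$\gamma\in\Pi$, then $P(\gamma\omega(z))=0$. By Lemma \ref{ideal}, the
polynomial function $\gamma\mapsto P(\gamma\omega(z))$ is not identically zero
on $\Pi$. The Zariski closure of $\Pi$ is connected, so this function vanishes
on no non-empty open subset of $\Pi$. Since it is analytic on the $\ell$-adic
Lie group $\Pi$, its zero set has Haar measure zero. This proves the claim.

By dominated convergence, there is a positive integer $M$ such that
\begin{equation}
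\label{average}
\int_\Phi\min(\ord\tilde s,M)\le\varepsilon M.
\end{equation}
By Lemma \ref{periods} there are a finite subcover $Y$ of $\Zt\to Z$, and an
analytic function $s$ on the preimage of $S$ in $Y\otimes_\tau\Cl$, such that
$$|s-\tilde s|\le\ell^{-2M}\quad\text{on }\widetilde S.$$
The $F$-scheme $Y$ is integral, the composite $Y\to Z\to\A^d_F$ is finite and
is \'etale over $a$, and $|s|\le1$. The measure on $\Phi$ induces the uniform
measure on the fibre of $Y$ over $a$, and
$\min(\ord s,M)=\min(\ord\tilde s,M)$. By (\ref{average}), the hypotheses of
the Concentration Theorem hold.

Let $x\in\Sigma_M$, and let $y\in Y(\Qb)$ be the image of its chosen lift. If
$\sigma$ lies in the set in (\ref{many}), then $P_x(\omega(\sigma x))=0$.
Therefore $|\tilde s(\sigma x)|\le\ell^{-2M}$, and so $\ord s(\sigma y)\ge2M$.
By the Concentration Theorem, these points $y$ are not Zariski dense in $Y$.
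Since $Y$ is irreducible and finite over $Z$, the set $\Sigma_M$ is not dense
in $Z$. This contradiction completes the proof.

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{picard}]
It suffices to treat one degree $w=2j$ at a time, after passing to a cover of
$Z$ as in \S\ref{lemmas}. By the Open Image Theorem we may assume that
$\fr\subseteq\fg_x$. Let $A_0\subseteq V_B$ be the span of the algebraic cycle
classes, and let $A$ be the $\fh_B$-submodule that it generates. The algebra
$\fg_x$ acts on $A_0\otimes\Q_\ell$ by scalars, so the semisimple algebra $\fr$
kills $A_0$. Thus $A\otimes\Q_\ell$ is generated from $A_0$ by the simple
ideals of $\fh$ that are not ramified.

Take $\sigma$ and $\beta$ as in Lemma \ref{compare}. The operator
$\Theta(\sigma x)$ commutes with those ideals and is multiplication by $j$ on
$A_0$. So it is multiplication by $j$ on $A\otimes\Cl$. By (ii) of that lemma,
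$\beta$ preserves $A\otimes\Cl$, and then by (i), $A$ consists of Hodge
classes. By Lemma \ref{definite}, the monodromy group fixes $A$.

When $j=1$, it follows from 4.1.1 of \cite{HodgeII} and the semisimplicity of
polarizable Hodge structures that each element of $A_0$ is the restriction of a
Hodge class on a smooth compactification of $\X_\C$. By the Lefschetz theorem
on $(1,1)$-classes, that class comes from a $\Q$-divisor. So the injective
specialization map on rational N\'eron--Severi groups is surjective.
\end{proof}

\begin{proof}[Proof of Corollary \ref{MT}]
Consider the moduli space of $g$-dimensional principally polarized abelian
varieties with level $3$ structure. Its points of Faltings height at most $c$
have bounded Weil height, by the comparison in \S 3 of \cite{Faltings}. Apply
case (a) of the Open Image Theorem with $w=1$, then apply it to the smooth
strata of $Z'$, and so on. We obtain finitely many smooth irreducible locally
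closed subvarieties $Z_i$ such that every point $x$ of Faltings height at most
$c$ lies on some $Z_i$ and satisfies $\fg_x=\fg$ for the universal family over
that $Z_i$. Two fibres of the Tate module on $Z_i$ are identified by a
symplectic similitude of lattices that respects $\fg$. This proves (i).

For (ii), replace each abelian variety $A$ by $(A\times A^t)^4$, where $A^t$ is
the dual. This has a principal polarization by Zarhin's trick. The dimension
and the height are multiplied by $8$, while the Mumford--Tate group and the
validity of the conjecture are unchanged. Only finitely many $A$ give the same
product, by \cite{LOZ}. So we may use the $Z_i$ above, for $8g$ and $8c$, and
discard those that are points.

Let $x$ lie on one of the remaining $Z_i$, with $\fg_x=\fg$. Then $\fh\ne0$,
because a family of abelian varieties with finite monodromy is isotrivial. Let
$\fm$ be the Lie algebra of the Mumford--Tate group at $x$. By \cite{Deligne},
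$$\fh\subseteq\fg_x\subseteq\fm\otimes\Q_\ell.$$
Since $\fh_B$ is a Hodge substructure of $\End(V_B)$, it is a non-zero
semisimple ideal of $\fm$. If $[\fm,\fm]$ is simple, it follows that
$[\fm,\fm]\otimes\Q_\ell\subseteq\fg_x$. The identity component of the
$\ell$-adic algebraic monodromy group always has the same connected centre as
the Mumford--Tate group over $\Q_\ell$ (Theorem 1.3.1 of \cite{Vasiu}). Hence
the conjecture holds for $\ell$. It then holds for every prime, by Theorem 4.3
of \cite{LP}.

Finally, suppose that the endomorphism ring is $\Z$. Then $V_B\otimes\C$ is an
irreducible $\fm\otimes\C$-module, and so is a tensor product of modules over
the simple factors. Since $\Theta_\infty$ has only two eigenvalues, it has a
non-zero component in only one of these factors. It has a non-zero component in
every simple ideal of $[\fm,\fm]$, by the definition of $\fm$. Hence
$[\fm,\fm]$ is simple.
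\end{proof}

\end{document}
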